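\documentclass[11pt,reqno]{amsart}

\usepackage{amsmath,amssymb,mathtools}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red,urlcolor=blue]{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\inner}[2]{\left\langle #1,#2\right\rangle}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\id}{\operatorname{Id}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}

\title[Complete Hypersurfaces of Constant Gauss Curvature]
{Complete Noncompact Hypersurfaces of Constant Gauss Curvature
in Euclidean Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

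\subjclass[2020]{Primary 53C42; Secondary 53A07, 35J96}
\keywords{Gauss--Kronecker curvature, complete hypersurface, Hilbert's theorem,
Efimov's theorem, isoparametric family}

\begin{document}

\begin{abstract}
For $m=4,7,13,25$, we construct a noncompact, properly embedded, real
analytic hypersurface of $\R^{m+1}$ satisfying
\[
    K=1,
\]
where $K$ is the Gauss--Kronecker curvature.  In the three odd dimensions
the opposite normal gives $K=-1$.  Hence the theorems of Liebmann and Hilbert
on complete surfaces of constant curvature do not extend to hypersurfaces.
We prescribe the Gauss image to be one side of a minimal Cartan
hypersurface, a domain whose first moment vanishes, and solve for the support
function.  A finite area identity places the boundary of this domain at
infinite distance.  No other isoparametric family admits such a solution.
We also obtain complete noncompact hypersurfaces with $K$ uniformly as close
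to $1$ as we wish, in every dimension $m\geq3$ other than $8$ and the
multiples of $16$.  In particular, Efimov's theorem fails for the
Gauss--Kronecker curvature already in $\R^4$.
\end{abstract}

\maketitle

\section{Introduction}

Let $X:M^m\to\R^{m+1}$, $m\geq2$, be a connected immersed hypersurface with
unit normal $\nu$, shape operator $A=d\nu$, and Gauss--Kronecker curvature
$K=\det A$.  We study the complete solutions of
\begin{equation}\label{eq:constant}
    K=c,\qquad c\in\R\setminus\{0\}.
\end{equation}

For $m=2$ they have been known since 1901.  If $c>0$, the surface is compact,
and Liebmann~\cite{Liebmann} proved that it is a round sphere.  If $c<0$,
Hilbert~\cite{Hilbert} proved that there is no solution.
Efimov~\cite{Efimov} weakened Hilbert's hypothesis to $K\leq c<0$.  Thus a
complete surface in $\R^3$ with $\inf|K|>0$ is always compact.

Parts of this picture are known to persist for $m\geq3$.  A closed solution
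of \eqref{eq:constant} is convex, and is a sphere by the theorem of
S\"uss~\cite{Suss}.  Smyth and Xavier~\cite{SmythXavier} extended Efimov's
theorem to the Ricci curvature of hypersurfaces in $\R^4$, and to higher
dimensions when the sectional curvature omits some real value.  For the
scalar curvature, on the other hand, Okayasu~\cite{Okayasu} found a complete
hypersurface of $\R^4$ on which it is a negative constant.  Rotational
solutions of \eqref{eq:constant} were studied by Liu and Dai~\cite{LiuDai}.
These include noncompact hypersurfaces of finite volume which, like the
pseudosphere, end at a singular edge and are not complete.

The methods of Hilbert and Efimov are two-dimensional.  The elliptic methods
used in the closed case need $A$ to be definite.  When $A$ is indefinite,
\eqref{eq:constant} is a hyperbolic or ultrahyperbolic Monge--Amp\`ere
equation, and the difficulty is to continue a solution indefinitely without
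meeting an edge.

Our approach has features in common with the recent proof by Wang~\cite{Wang} that closed
immersed Gauss curvature shrinkers are round.  Wang describes a convex piece
of the shrinker by a support function on its Gauss image, and passes to a
polar hypersurface for which the boundary of that image lies at infinity.
Two facts then exclude such a boundary.  The first is a finite area lemma,
which rests on the divergence of $\int_0 ds/s$.  The second is the vanishing
first moment of surface area measure, used through an interiority lemma that
Wang attributes to Saroglou.  It is incompatible with the recession
directions of an unbounded convex set.

Here we construct a hypersurface instead of excluding one.  The
first moment still forbids every Gauss image contained in a hemisphere, which
explains the edge of the pseudosphere.  It does not forbid the region where
a harmonic cubic is positive.  On such a region the divergence of
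$\int_0 ds/s$ works in our favor, since it prevents the hypersurface from
ending at finite distance.

The question is whether the round sphere is the only complete solution of
\eqref{eq:constant}.  To our knowledge it has been open in every dimension
$m\geq3$.  We show that the answer is negative.

\begin{theorem}[Main theorem]\label{thm:main}
Let $k\in\{1,2,4,8\}$ and $m=3k+1$.  There is a connected, noncompact,
properly embedded, real analytic hypersurface $M^m\subset\R^{m+1}$ without
boundary such that, for a suitable unit normal,
\[
    K=1\qquad\text{on }M.
\]
In particular, $M$ is complete.  Its Gauss map is a diffeomorphism onto one
side of a minimal Cartan hypersurface of $\Sph^m$, and
$\Vol(M)=\frac12\Vol(\Sph^m)$.  For $m=7,13,25$, the opposite normal gives
$K=-1$.
\end{theorem}

If an arbitrarily small error is allowed, examples exist in most dimensions.
In odd dimensions, reversing the normal again gives the opposite sign.

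\begin{theorem}\label{thm:pinched}
Let $m\geq3$, and assume that $m\neq8$ and that $16$ does not divide $m$.  For
every $\delta>0$ there is a connected, noncompact, complete, properly immersed,
real analytic hypersurface $M^m\to\R^{m+1}$ with $|K-1|<\delta$ everywhere.
\end{theorem}

The four dimensions in Theorem~\ref{thm:main} are the only ones that
isoparametric symmetry can produce.  The terms in the next statement are
recalled in Section~\ref{sec:preliminaries}.

\begin{theorem}\label{thm:only-three}
Consider an isoparametric family of $\Sph^m$ with $g$ distinct principal
curvatures.  Let $D\subsetneq\Sph^m$ be a connected open union of its leaves.
If a smooth function on $D$, constant on each leaf, is the support function
of a complete hypersurface satisfying \eqref{eq:constant}, then $g=3$.
\end{theorem}

We do not decide whether \eqref{eq:constant} has a complete noncompact
solution in the remaining dimensions, nor whether it has one with $m$ even
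and $c<0$.

In outline, the proof of Theorem~\ref{thm:main} runs as follows.  The support
function is taken constant on the leaves of Cartan's family, so that the
hypersurface is generated by a plane curve in a sector of angle $\pi/3$.  The
curve leaves one side of the sector orthogonally, at distance $a$ from the
vertex, and bends away from the vertex.  For small $a$ it hits the other
side.  For large $a$ it becomes parallel to that side too early.  For an
intermediate $a$ it does neither, and it is then asymptotic to that side.

Shooting in an orbit space is a classical method, see Hsiang, Teng, and
Yu~\cite{HTY} and Okayasu~\cite{Okayasu}.  Cartan's cubic was used by
Nadirashvili, Tkachev, and Vl\u{a}du\c{t}~\cite{NTV} to produce singular
solutions of elliptic Hessian equations.  The examples in
Theorem~\ref{thm:pinched} are thin tubes around quadratic graphs, built from
Clifford systems as in~\cite{FKM}.

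Section~\ref{sec:preliminaries} collects notation and known results.
Section~\ref{sec:profile} derives the first moment obstruction and the
equation of the profile curve, and Section~\ref{sec:global} solves this
equation.  The three theorems are proved in
Sections~\ref{sec:proof-main}--\ref{sec:proof-only-three}.

\section{Preliminaries}\label{sec:preliminaries}

Throughout, $m\geq2$.  We write $\bar\nabla$ and $d\omega$ for the connection
and volume element of $\Sph^m$, and $d\mu$ for the volume element of a
hypersurface.  Symmetric bilinear forms are identified with self-adjoint
endomorphisms.

\begin{definition}
Let $D\subset\Sph^m$ be open and $h\in C^\infty(D)$.  Set
\begin{equation}\label{eq:X-and-r}
    X_h(v)=\bar\nabla h(v)+h(v)v,
    \qquad
    r[h]=\bar\nabla^2h+h\id.
\end{equation}
If $r[h]$ is invertible everywhere, we call $h$ the \emph{support function}
of the hypersurface $X_h$.
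\end{definition}

If $h$ is extended homogeneously with degree one, then $X_h$ is its Euclidean
gradient, and $r[h]$ is its Euclidean Hessian restricted to $v^\perp$.  The
following facts are standard and need no convexity.

\begin{lemma}\label{lem:support}
If $r[h]$ is invertible on $D$, then $X_h$ is an immersion with unit normal
$\nu(v)=v$, and
\begin{equation}\label{eq:dictionary}
    A=r[h]^{-1},\qquad K=\frac1{\det r[h]},\qquad
    d\mu=|\det r[h]|\,d\omega.
\end{equation}
If in addition $|X_h(v)|\to\infty$ as $v\to\partial D$, then $X_h$ is proper
and its induced metric is complete.
\end{lemma}

\begin{proof}
Differentiating \eqref{eq:X-and-r} gives $dX_h=r[h]$, as a map from $v^\perp$
to itself.  This proves \eqref{eq:dictionary}.  Under the additional
hypothesis, the preimage of a closed ball is a closed subset of $D$ that stays
away from $\partial D$, so it is compact.  Intrinsic distances dominate
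Euclidean ones.  Hence closed bounded subsets of the induced metric are
compact.
\end{proof}

We shall use two classical theorems.

\begin{theorem}[Van Heijenoort \cite{vH}]\label{thm:vH}
A connected complete immersed hypersurface of $\R^{m+1}$, $m\geq2$, whose
shape operator is definite everywhere is embedded, and its image is the
boundary of a closed convex set.
\end{theorem}

An \emph{isoparametric family} of $\Sph^m$ consists of a closed connected
hypersurface with constant principal curvatures, its parallel hypersurfaces,
and its two focal submanifolds $M_\pm$.  We call all of these \emph{leaves}.

\begin{theorem}[Cartan \cite{Cartan}, M\"unzner \cite{Munzner}; see
{\cite[Chapter~3]{CecilRyan}}]\label{thm:CM}
Consider an isoparametric family with $g$ distinct principal curvatures, and
let $t$ be the distance from $M_+$.  Then $g\in\{1,2,3,4,6\}$, the leaves are
the level sets of $t:\Sph^m\to[0,\pi/g]$, and $M_-=\{t=\pi/g\}$.  Moreover:
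\begin{enumerate}[label=\textup{(\roman*)}]
\item each $v\notin M_+\cup M_-$ has a unique representation
$v=\cos t\,p+\sin t\,\xi$, where $0<t<\pi/g$, $p\in M_+$, and $\xi$ is a unit
normal to $M_+$ in $\Sph^m$ at $p$;
\item on the leaf through such a point, $\bar\nabla^2t$ has the eigenvalues
$\cot(t+j\pi/g)$, $0\leq j<g$, with constant multiplicities $k_j\geq1$
satisfying $k_{j+2}=k_j$, indices being taken modulo $g$;
\item $\cos gt$ is the restriction of a homogeneous polynomial $F$ of degree
$g$;
\item families with $g=3$ exist exactly when $m=3k+1$ and $k\in\{1,2,4,8\}$.
In that case $k_0=k_1=k_2=k$, and $M_+$ is the projective plane over the
normed division algebra of dimension $k$.
\end{enumerate}
\end{theorem}

For $g=3$, the leaf $\{t=\pi/6\}=\{F=0\}$ is the \emph{minimal Cartan
hypersurface}.  In the lowest case, $\R^5$ is the space of traceless symmetric
$3\times3$ matrices, $F$ is a multiple of the determinant, and $M_+$ is the
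Veronese surface.

The next lemma is the classical first moment identity, for complete
hypersurfaces in place of convex bodies.  We include the short proof.

\begin{lemma}[First moment lemma]\label{lem:moment}
If $X:M^m\to\R^{m+1}$ is connected, oriented, complete, and of finite volume,
then
\[
    \int_M\nu\,d\mu=0.
\]
\end{lemma}

\begin{proof}
Fix a unit vector $e$ and put $Z=\inner{X}{\nu}e^\top-\inner{e}{\nu}X^\top$,
where $\top$ denotes the tangential part.  With $H=\operatorname{tr}A$, we have
\begin{gather*}
    \nabla\inner{X}{\nu}=AX^\top,\qquad \nabla\inner{e}{\nu}=Ae^\top,\\
    \Div X^\top=m-H\inner{X}{\nu},\qquad \Div e^\top=-H\inner{e}{\nu}.
\end{gather*}
Therefore $\Div Z=-m\inner{e}{\nu}$.  Let $B_R$ be the intrinsic ball about a
fixed point $p_0$.  Choose a Lipschitz function $0\leq\chi\leq1$ with $\chi=1$
on $B_R$, $\chi=0$ outside $B_{2R}$, and $|\nabla\chi|\leq1/R$.  It has compact
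support by completeness.  Since $|Z|\leq2|X|\leq2|X(p_0)|+4R$ on $B_{2R}$,
\[
    m\left|\int_M\chi\inner{e}{\nu}d\mu\right|
    \leq\frac{2|X(p_0)|+4R}{R}\,\Vol(M\setminus B_R).
\]
The right side tends to zero as $R\to\infty$.
\end{proof}

\section{The Gauss image and the associated profile curve}\label{sec:profile}

We first record what the first moment forbids.  Part (ii) below is classical.
Its proof sets the first moment against a recession direction, as
in~\cite{Wang}.

\begin{proposition}\label{prop:obstruction}
Let $X:M^m\to\R^{m+1}$ be connected, oriented, and complete, with $\inf|K|>0$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If the Gauss map is injective, its image lies in no closed hemisphere.
\item If $A$ is definite at one point, then $M$ is compact.
\end{enumerate}
\end{proposition}

\begin{proof}
In case (i), $\Vol(M)\leq\Vol(\Sph^m)/\inf|K|$, so Lemma~\ref{lem:moment}
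applies.  If $\inner{\nu}{e}\leq0$ everywhere for some $e\neq0$, it gives
$\inner{\nu}{e}\equiv0$.  This is impossible because $\nu$ is a local
diffeomorphism.

In case (ii), $A$ is definite everywhere, since $K$ never vanishes.  By
Theorem~\ref{thm:vH}, $M$ bounds a closed convex set, and we may take $\nu$ to
be the outward normal.  The boundary contains no segment, so $\nu$ is
injective.  If the set were unbounded, it would contain a ray, with direction
$e$ say.  Then $\inner{\nu}{e}\leq0$ on $M$, contrary to (i).
\end{proof}

A noncompact example with injective Gauss map must therefore be indefinite,
and its Gauss image must surround the origin.  We look for that image among
unions of isoparametric leaves.

Fix an isoparametric family and let $h=\phi(t)$.  Define the \emph{profile
curve} $z$ in $\mathbb C$, the function $\rho$, and the real linear forms
$\ell_j$ by
\begin{equation}\label{eq:profile}
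    z=e^{it}(\phi+i\phi'),\qquad \rho=\phi''+\phi,\qquad
    \ell_j(z)=\im\bigl(e^{ij\pi/g}z\bigr),\quad 0\leq j<g.
\end{equation}
The lines $\{\ell_j=0\}$ cut the plane into open sectors of angle $\pi/g$,
which we call \emph{chambers}.

\begin{lemma}\label{lem:profile}
We have $z'=i\rho e^{it}$.  At $v=\cos t\,p+\sin t\,\xi$ with $0<t<\pi/g$,
\begin{equation}\label{eq:X-profile}
    X_h(v)=(\re z)\,p+(\im z)\,\xi,
\end{equation}
and the eigenvalues of $r[h]$ are $\rho$, with multiplicity one, and
\begin{equation}\label{eq:radii}
    \frac{\ell_j(z)}{\sin(t+j\pi/g)},\quad\text{with multiplicity }k_j,
    \qquad 0\leq j<g.
\end{equation}
Conversely, if a plane curve satisfies $z'=i\rho e^{it}$ for some real function
$\rho$, then \eqref{eq:profile} holds with $\phi=\re(e^{-it}z)$.
\end{lemma}

\begin{proof}
The formula for $z'$ is immediate.  Since $\bar\nabla t=-\sin t\,p+\cos t\,\xi$,
the identity $X_h=\phi v+\phi'\bar\nabla t$ gives \eqref{eq:X-profile}.  Next,
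\[
    r[h]=\phi''\,dt\otimes dt+\phi'\,\bar\nabla^2t+\phi\id.
\]
By Theorem~\ref{thm:CM}(ii), its eigenvalues are $\rho$ and
$\phi+\phi'\cot(t+j\pi/g)$.  The latter equal \eqref{eq:radii}, because
$\ell_j(z)=\phi\sin(t+j\pi/g)+\phi'\cos(t+j\pi/g)$.

For the converse, $(e^{-it}z)'=-ie^{-it}z+i\rho$.  The real part of this
identity is $\phi'=\im(e^{-it}z)$, and its imaginary part is
$\phi''=-\phi+\rho$.
\end{proof}

\section{The global solution of the profile equation}\label{sec:global}

In this section $g=3$, and $k$ is the common multiplicity.  Write $z=x-iy$, so
that
\[
    \ell_0=-y,\qquad
    \ell_1=\tfrac{\sqrt3}{2}x-\tfrac12y,\qquad
    \ell_2=\tfrac{\sqrt3}{2}x+\tfrac12y.
\]
Put
\[
    P=y(3x^2-y^2)=4y\ell_1\ell_2=-\im(z^3).
\]
Since $4\sin t\sin(t+\pi/3)\sin(t+2\pi/3)=\sin3t$, Lemma~\ref{lem:profile} gives
\begin{equation}\label{eq:det-three}
    \det r[h]=\rho\left(\frac{-P}{\sin3t}\right)^k.
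\end{equation}
We impose $\rho=-(\sin3t/P)^k$.  The equation $z'=i\rho e^{it}$ then becomes
\begin{equation}\label{eq:ODE}
    x'=\left(\frac{\sin3t}{P}\right)^k\sin t,\qquad
    y'=\left(\frac{\sin3t}{P}\right)^k\cos t.
\end{equation}
This system is singular at $t=0$, $y=0$, where we wish to start.

\begin{lemma}\label{lem:local}
For each $a>0$, \eqref{eq:ODE} has a real analytic solution near $t=0$ such
that $x$ is even, $y$ is odd, $x(0)=a$, and $y'(0)>0$.  Locally in $a$, these
solutions are defined on a common interval and depend continuously on $a$.
\end{lemma}

\begin{proof}
Write $x=a+t\alpha(t)$ and $y=t\beta(t)$, and set
\[
    G(t,\alpha,\beta)
    =\left(\frac{\sin3t}{t\,\bigl(3(a+t\alpha)^2-t^2\beta^2\bigr)}\right)^k.
\]
Then \eqref{eq:ODE} reads $x'=G\beta^{-k}\sin t$ and $y^ky'=t^kG\cos t$.  It is
therefore enough to solve
\begin{equation}\label{eq:fixed-point}
\begin{aligned}
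    \alpha(t)&=\int_0^1\sin(\lambda t)\,(G\beta^{-k})(\lambda t)\,d\lambda,\\
    \beta(t)&=\left((k+1)\int_0^1\lambda^k\cos(\lambda t)\,G(\lambda t)\,
        d\lambda\right)^{1/(k+1)},
\end{aligned}
\end{equation}
where $G(t)$ stands for $G(t,\alpha(t),\beta(t))$.

Let $\beta_0=a^{-2k/(k+1)}$.  Consider the pairs of holomorphic functions on the
disc $\{|t|<\varepsilon\}$ that are real on the real axis, with $\alpha$ odd,
$\beta$ even, $|\alpha|\leq1$, and $|\beta-\beta_0|\leq\beta_0/2$.  They form a
complete metric space in the supremum norm.  For $\alpha$ and $\beta$ in these
ranges,
\[
    G=a^{-2k}+O(\varepsilon),\qquad
    |\partial_\alpha G|+|\partial_\beta G|=O(\varepsilon),\qquad
    \sin(\lambda t)=O(\varepsilon).
\]
We use the principal root in \eqref{eq:fixed-point}.  The right sides then
respect the parity and reality conditions, differ from $(0,\beta_0)$ by
$O(\varepsilon)$, and have Lipschitz constant $O(\varepsilon)$.  For small
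$\varepsilon$ they define a contraction of this space.  All estimates are
locally uniform in $a$, so the fixed point is continuous in $a$.
\end{proof}

For $t>0$ we pass to the arc length $s$ of the profile, measured from the
point $(a,0)$.  Denoting $d/ds$ by a dot, we obtain
\begin{equation}\label{eq:arc}
    \dot x=\sin t,\qquad \dot y=\cos t,\qquad
    \dot t=\left(\frac{P}{\sin3t}\right)^k.
\end{equation}
This system is real analytic on all of $\R^2\times(0,\pi/3)$.  For small $s>0$,
the solution of Lemma~\ref{lem:local} lies in
\[
    \Omega=\{(x,y,t):y>0,\ \ell_1>0,\ 0<t<\pi/6\}.
\]
While it stays in $\Omega$, we have $P>0$, the functions $x,y,t$ increase
strictly, and
\begin{equation}\label{eq:monotone}
    \tfrac{\sqrt3}{2}s\leq y\leq s,\qquad a\leq x\leq a+s,\qquad
    \dot\ell_1=-\sin\left(\tfrac\pi6-t\right).
\end{equation}
Integrating the last equation in \eqref{eq:arc} gives the finite area identity
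\begin{equation}\label{eq:area}
    \int_0^sP^k\,ds'=\int_0^{t(s)}\sin^k3\tau\,d\tau\leq\frac\pi6.
\end{equation}
Up to a constant factor, the left side is the volume of the part of the
hypersurface generated so far.

It follows from \eqref{eq:monotone} that the solution either remains in
$\Omega$ for all $s>0$, or first reaches $\partial\Omega$ at a finite $s$, at a
point where $t=\pi/6$ or $\ell_1=0$.  The next lemma excludes the case in which
both equalities hold.  It uses the same divergent integral as the finite area lemma
of~\cite{Wang}.

\begin{lemma}\label{lem:corner}
The solution cannot pass from $\Omega$ to the set $\{t=\pi/6,\ \ell_1=0\}$ in
finite arc length.
\end{lemma}

\begin{proof}
Suppose that it first leaves $\Omega$ through this set, at $s=s_1$.  Fix
$s_0\in(0,s_1)$ and put $E=\ell_1+(\pi/6-t)$.  On $[s_0,s_1)$ the functions $x$
and $y$ are bounded, and $\sin3t$ has a positive lower bound.  Since $k\geq1$,
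we get $\dot t\leq C\ell_1$.  With \eqref{eq:monotone} this gives
$0<-\dot E\leq CE$, after increasing $C$.  As $E(s_1)=0$,
\[
    C(s_1-s_0)\geq\int_0^{E(s_0)}\frac{dE}{E}=\infty,
\]
which is absurd.
\end{proof}

Let $\mathcal A$ be the set of $a>0$ for which the solution first leaves
$\Omega$ at a point with $t=\pi/6$ and $\ell_1>0$.  Let $\mathcal B$ be the set
for which it first leaves at a point with $\ell_1=0$ and $t<\pi/6$.

\begin{lemma}\label{lem:shooting}
The sets $\mathcal A$ and $\mathcal B$ are disjoint, open, and nonempty.
\end{lemma}

\begin{proof}
They are disjoint by definition.  At an exit point of the first kind
$\dot t>0$, and at one of the second kind $\dot\ell_1<0$.  Both exits are thus
transversal.  Openness follows from Lemma~\ref{lem:local} and continuous
dependence for \eqref{eq:arc}.

Let $a$ be large.  While $s\leq1$ and the solution is in $\Omega$,
\eqref{eq:monotone} gives
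\[
    P\geq\tfrac{\sqrt3}{2}(3a^2-1)s,\qquad
    \ell_1\geq\tfrac{\sqrt3}{2}a-\tfrac12>0.
\]
By the first inequality and \eqref{eq:area}, the solution leaves $\Omega$
before $s=1$.  By the second, $a\in\mathcal A$.

Let $a$ be small.  While $s\leq4a$ and the solution is in $\Omega$, we have
$P\leq|z|^3\leq(5a)^3$.  Then \eqref{eq:area} forces $t\leq\pi/12$, and so
\[
    \dot\ell_1\leq-\sin\frac\pi{12}<-\frac14.
\]
Initially $\ell_1=\frac{\sqrt3}{2}a<a$.  Hence $\ell_1$ vanishes before $s=4a$,
at a point with $t\leq\pi/12$.  Thus $a\in\mathcal B$.
\end{proof}

\begin{proposition}\label{prop:global}
For some $a>0$, the solution of Lemma~\ref{lem:local} extends to a real
analytic solution of \eqref{eq:ODE} on $[0,\pi/6)$ such that
\begin{equation}\label{eq:in-sector}
    0<y<\sqrt3\,x\qquad\text{for }0<t<\pi/6.
\end{equation}
The function $|z|$ is strictly increasing, and $|z|\to\infty$ as $t\to\pi/6$.
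\end{proposition}

\begin{proof}
Since $(0,\infty)$ is connected, Lemma~\ref{lem:shooting} provides
$a\notin\mathcal A\cup\mathcal B$.  By Lemma~\ref{lem:corner}, the corresponding
solution stays in $\Omega$ for all $s>0$.  In particular \eqref{eq:in-sector}
holds.  Because $\ell_1$ remains positive, \eqref{eq:monotone} gives
\[
    \int_0^\infty\sin\left(\tfrac\pi6-t\right)ds\leq\tfrac{\sqrt3}{2}a.
\]
The increasing function $t(s)$ therefore tends to $\pi/6$.  As $\dot t>0$, we
may use $t\in(0,\pi/6)$ as the parameter.  Finally, $x$ and $y$ are positive and
strictly increasing, and $y\geq\frac{\sqrt3}{2}s\to\infty$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof-main}

Take Cartan's family in $\Sph^m$, $m=3k+1$, and the solution $(x,y)$ of
Proposition~\ref{prop:global}.  Define
\[
    D=\{t<\pi/6\}=\{F>0\},\qquad
    \phi=x\cos t-y\sin t,\qquad h=\phi(t)\quad\text{on }D.
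\]
The domain $D$ is an open disc bundle over $M_+$, so it is connected and
noncompact.  By Lemma~\ref{lem:profile}, the profile curve of $h$ is $z=x-iy$.

The function $h$ is real analytic on $D\setminus M_+$.  Near $t=0$, the function
$\phi$ is even and analytic, hence an analytic function of $t^2$.  Also
$\cos3t=1-\frac92t^2+\cdots$ can be inverted analytically as a function of
$t^2$.  Thus, near $M_+$, $h$ is an analytic function of the polynomial
$F=\cos 3t$.  So $h$ is real analytic on all of $D$.

Equations \eqref{eq:det-three} and \eqref{eq:ODE} give
\[
    \det r[h]=(-1)^{k+1}
\]
on $D\setminus M_+$, and by continuity on $D$.  Moreover,
$|X_h|=|z|\to\infty$ at $\partial D$.  By Lemma~\ref{lem:support}, $X_h$ is a
proper and complete real analytic immersion with $K=(-1)^{k+1}$.  For $k=1$
this is $K=1$.  For $k=2,4,8$ the dimension $m$ is odd, so the two choices of
normal give $K=-1$ and $K=1$.

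We next check that $X_h$ is injective.  Since $|z|$ is strictly increasing,
$|X_h(v)|$ determines $t$.  On $M_+$ we have $X_h(p)=ap$.  For $t>0$,
\eqref{eq:X-profile} gives
\[
    \frac{X_h(v)}{|X_h(v)|}=\cos\vartheta\,p+\sin\vartheta\,(-\xi),
    \qquad \vartheta=\arctan\frac yx .
\]
By \eqref{eq:in-sector}, $0<\vartheta<\pi/3$.  Theorem~\ref{thm:CM}(i) shows that
this point determines $p$ and $\xi$, and hence $v$.  A proper injective
immersion is an embedding.

Let $M=X_h(D)$.  Its Gauss map is $X_h^{-1}$ or $-X_h^{-1}$, a diffeomorphism
onto $\{F>0\}$ or $\{F<0\}$.  Since $F$ is odd, \eqref{eq:dictionary} yields
$\Vol(M)=\omega(D)=\frac12\Vol(\Sph^m)$.  \qed

\section{Proof of Theorem~\ref{thm:pinched}}\label{sec:proof-pinched}

The case $m=4$ is contained in Theorem~\ref{thm:main}.  Every other dimension
in the statement can be written as
\[
    m=(2l+1)k,\qquad l\geq1,\quad k\in\{1,2,4,8\}.
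\]
Put $q=k+1$ and $n=2lk$, so that $m+1=q+n$ and $n\geq q$.  Let $\F$ be the
normed division algebra of dimension $k$.  For $\eta=(b,c)\in\R\oplus\F=\R^q$,
the map
\[
    (f_1,f_2)\longmapsto(bf_1+\bar cf_2,\ cf_1-bf_2)
\]
of $\F^2$ is symmetric and traceless, and its square is $|\eta|^2\id$.  The
direct sum of $l$ copies is a symmetric endomorphism $J(\eta)$ of $\R^n$.  It is
linear in $\eta$ and has the eigenvalues $\pm|\eta|$, each with multiplicity
$lk$.

Write $v=(\eta,\zeta)\in\R^q\times\R^n$ and $\tau=|\eta|$.  The domain
$D=\{v\in\Sph^m:\eta\neq0\}$ is connected, because $q\geq2$.  On $D$ define
\[
    h=h_0+\varepsilon\psi,\qquad
    h_0=\tfrac12\inner{J(\eta)^{-1}\zeta}{\zeta},\qquad
    \psi=\tau^N,\qquad N=\frac{n+2q}{k}>4.
\]
Below, $C$ and the constants in $O(\cdot)$ depend only on $m$.

Set $w=J(\eta)^{-1}\zeta$.  On the sphere, $1+|w|^2=\tau^{-2}$.  The function
$h_0$ is homogeneous of degree one, and its first and second Euclidean
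derivatives in the direction $V=(\eta_1,\zeta_1)$ are
\begin{equation}\label{eq:h0}
    \inner{w}{\zeta_1}-\tfrac12\inner{J(\eta_1)w}{w}
    \qquad\text{and}\qquad
    \inner{J(\eta)^{-1}LV}{LV},
\end{equation}
where $LV=\zeta_1-J(\eta_1)w$.  The first formula gives $|X_{h_0}|\geq|w|$.
Since $X_\psi$ is bounded, it follows that
\begin{equation}\label{eq:proper}
    |X_h(v)|\to\infty\qquad\text{as }v\to\partial D.
\end{equation}

Fix $v\in D$.  The kernel $W$ of $L$ has dimension $q$ and contains $v$, so
\[
    T_v\Sph^m=(W\cap v^\perp)\oplus W^\perp,
\]
with summands of dimensions $k$ and $n$.  We have
$|J(\eta_1)w|=|\eta_1||w|$.  Hence $LL^*$ has the eigenvalue $1+|w|^2=\tau^{-2}$
with multiplicity $q$, and its remaining eigenvalues equal $1$.  By
\eqref{eq:h0}, $r[h_0]$ annihilates $W\cap v^\perp$, and its restriction $B$ to
$W^\perp$ satisfies
\begin{equation}\label{eq:B}
    \det B=(-1)^{lk}\tau^{-n-2q}=(-1)^{lk}\tau^{-Nk},
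    \qquad \|B^{-1}\|\leq\tau\leq1.
\end{equation}

The points of the great sphere $W\cap\Sph^m$ are $(\eta_1,J(\eta_1)w)$ with
$|\eta_1|^2(1+|w|^2)=1$.  Thus $\psi$ is constant on this totally geodesic
sphere, and the form $r[\psi]$ restricts to $\tau^N\id$ on $W\cap v^\perp$.
Also $\|r[\psi]\|\leq C\tau^{N-2}$.  In the above splitting, therefore,
\[
    r[h]=\begin{pmatrix}
       \varepsilon\tau^N\id&\varepsilon S^*\\
       \varepsilon S&B+\varepsilon Q
    \end{pmatrix},
    \qquad \|S\|+\|Q\|\leq C\tau^{N-2}.
\]
For small $\varepsilon>0$, \eqref{eq:B} gives
$\det(B+\varepsilon Q)=(1+O(\varepsilon))\det B$ and
\[
    \|S^*(B+\varepsilon Q)^{-1}S\|\leq C\tau^{2N-4}\leq C\tau^N.
\]
Taking the Schur complement, we conclude that
\[
\begin{aligned}
    \det r[h]
    &=\det(B+\varepsilon Q)\,
      \det\bigl(\varepsilon\tau^N\id
          -\varepsilon^2S^*(B+\varepsilon Q)^{-1}S\bigr)\\
    &=(-1)^{lk}\varepsilon^k\bigl(1+O(\varepsilon)\bigr),
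\end{aligned}
\]
uniformly on $D$.

By \eqref{eq:proper} and Lemma~\ref{lem:support}, $\varepsilon^{-k/m}h$ is the
support function of a complete, noncompact, properly immersed, real analytic
hypersurface with $K=(-1)^{lk}+O(\varepsilon)$.  If $lk$ is odd, then $m$ is
odd, and we reverse the normal.  It remains only to take $\varepsilon$ small.
\qed

\section{Proof of Theorem~\ref{thm:only-three}}\label{sec:proof-only-three}

Write $h=\phi(t)$ and $D=t^{-1}(I)$, where $I\subsetneq[0,\pi/g]$ is a
relatively open interval.  After scaling, $|\det r[h]|=1$.  By
Lemma~\ref{lem:profile}, on $I\cap(0,\pi/g)$ the function $\rho$ has a fixed
sign and $z$ stays in one chamber.  The arc length $s$ of $z$ satisfies
\begin{equation}\label{eq:area-general}
    \prod_j|\ell_j(z)|^{k_j}\,|ds|=\prod_j\sin^{k_j}(t+j\pi/g)\,|dt|.
\end{equation}

We first study an endpoint $t_*\notin I$ of $I$.  By \eqref{eq:X-profile} and
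completeness, the profile has infinite length as $t\to t_*$.  Orient $s$ so that
$s\to\infty$ there.  Then $\dot z$ and $z/s$ tend to a unit vector
$u=\pm ie^{it_*}$ in the closure of the chamber.  If $\ell_j(u)\neq0$, then
$|\ell_j(z)|\to\infty$.  The two sides of \eqref{eq:area-general} have finite
integral, so there is an index $j_0$, necessarily unique, with
\begin{equation}\label{eq:wall}
    \ell_{j_0}(u)=\pm\cos(t_*+j_0\pi/g)=0.
\end{equation}
Put $\lambda=|\ell_{j_0}(z)|$ and $\theta=|t-t_*|$.  Near the end,
$|\dot\lambda|=\sin\theta>0$, so $\lambda$ is monotone.  Using
\eqref{eq:area-general} again, we obtain
\begin{equation}\label{eq:asymptotic}
    \lambda\to0,\qquad \dot\lambda=-\sin\theta .
\end{equation}

Suppose moreover that $t_*\in\{0,\pi/g\}$, and let $j_1$ be the index with
$\sin(t_*+j_1\pi/g)=0$.  We claim that
\begin{equation}\label{eq:multiplicity}
    k_{j_0}>k_{j_1}.
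\end{equation}
Indeed, for large $s$, \eqref{eq:area-general} gives
$-\theta^{k_{j_1}}\dot\theta\geq\lambda^{k_{j_0}}$.  Multiply this by
$\theta\geq-\dot\lambda$ and integrate from $s$ to $\infty$.  The result is
$\theta^{k_{j_1}+2}\geq c_1\lambda^{k_{j_0}+1}$ with $c_1>0$.  Hence, for some
$c_2>0$,
\[
    -\dot\lambda\geq c_2\lambda^\gamma,\qquad
    \gamma=\frac{k_{j_0}+1}{k_{j_1}+2}.
\]
If \eqref{eq:multiplicity} failed, then $\gamma<1$, and $\lambda$ would vanish
at a finite value of $s$.  This is impossible inside a chamber.

\medskip
\noindent\emph{Case 1: $I=(t_1,t_2)$.}
For $g=1$, \eqref{eq:wall} gives $t_1=t_2=\pi/2$, a contradiction.  For $g\geq2$,
the limiting directions at the two ends make the angle
$\pi-(t_2-t_1)\geq\pi-\pi/g$.  They lie in one closed chamber, whose angle is
$\pi/g$.  This forces $g=2$, $t_1=0$, and $t_2=\pi/2$.  Then
\eqref{eq:multiplicity} gives $k_1>k_0$ at one end and $k_0>k_1$ at the other.
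So this case does not occur.

\medskip
\noindent\emph{Case 2: $I$ contains $0$ or $\pi/g$.}
Exchanging $M_+$ and $M_-$ if necessary, we may write $I=[0,t_*)$.  Then
$\phi'(0)=0$, and $z(0)=a$ is real.  Letting $t\to0$ in \eqref{eq:radii} shows
that the eigenvalues of $r[h]$ on $M_+$ are $\rho(0)$ and, if $g\geq2$, also $a$.
Since $D$ is noncompact, Proposition~\ref{prop:obstruction}(ii) shows that
$r[h]$ is indefinite.  Hence $g\geq2$ and $a\rho(0)<0$.  Replacing $h$ by $-h$
if necessary, we may assume that $a>0>\rho$.

The profile then lies in the chamber $-\pi/g<\arg z<0$ and moves in the
direction $e^{i(t-\pi/2)}$.  Its distance from the real axis increases, so
$j_0\neq0$ by \eqref{eq:asymptotic}.  Therefore $u=e^{-i\pi/g}$, that is,
\[
    t_*=\frac\pi2-\frac\pi g.
\]
Since $0<t_*\leq\pi/g$, we have $g=3$ or $g=4$.  If $g=4$, then $t_*=\pi/4$,
$j_0=1$, and $j_1=3$.  But $k_1=k_3$ by Theorem~\ref{thm:CM}(ii), contrary to
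\eqref{eq:multiplicity}.  Hence $g=3$.  \qed

\end{document}
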